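# Lossless decoupling in higher dimensions and Bourgain's subcritical Strichartz conjecture on the two-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove $\ell^2$ decoupling for the sphere and the paraboloid in $\mathbb R^n$, $n\ge3$, with a constant independent of the scale, for $2\le p<\frac{2(n-1)}{n-2}$. In $\mathbb R^3$ this range is sharp, and it settles Bourgain's conjecture on lossless subcritical Strichartz estimates on $\mathbb T^2$. In every dimension we obtain uniform $L^p$ bounds, with $p>2$, for toral eigenfunctions and Schrödinger waves. Combined with a criterion of Burq and Zhu, these prove their observability conjecture.

## 1. Results

The *spectrum* of a function is the support of its Fourier transform, where $e^{\mathrm ix\cdot\zeta}$ has frequency $\zeta$. For $\theta\in S^{n-1}$ and $0<\eta\le1$ put
$$\mathcal R(\theta,\eta)=\{\zeta\in\mathbb R^n:\ |\zeta-\theta|\le\eta,\ \big||\zeta|^2-1\big|\le\eta^2\}.$$

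**Theorem 1.** *Let $n\ge3$ and $2\le p<\frac{2(n-1)}{n-2}$. Then*
$$\Big\|\sum_{\theta\in\Theta}f_\theta\Big\|_{L^p(\mathbb R^n)}\le C_{n,p}\Big(\sum_{\theta\in\Theta}\|f_\theta\|_{L^p(\mathbb R^n)}^2\Big)^{1/2}\tag{1.1}$$
*in each of the following cases.*

*(a) $\Theta\subset S^{n-1}$ is $\eta$-separated and $f_\theta$ has spectrum in $\mathcal R(\theta,\eta)$.*

*(b) $\Theta\subset\mathbb R^{n-1}$ is finite and $1$-separated, and $f_\theta$ has spectrum in $\{(\xi,\tau):|\xi-\theta|\le1,\ |\tau-|\xi|^2|\le1\}$.*

**Corollary 2.** *Let $\mathbb T$ be any flat torus of dimension $d\ge2$, and let $2\le p<\frac{2d}{d-1}$. Then*
$$\|e^{\mathrm it\Delta}u_0\|_{L^p([0,1]\times\mathbb T)}\le C_{\mathbb T,p}\|u_0\|_{L^2(\mathbb T)}.$$
*In particular, this holds for all $p<4$ when $d=2$.*

**Corollary 3.** *Let $n\ge3$ and $2\le p<\frac{2(n-1)}{n-2}$. Every Laplace eigenfunction on a flat $n$-torus, with normalized measure, satisfies $\|u\|_p\le C_{n,p}\|u\|_2$.*

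**Corollary 4.** *Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ with $d\ge2$. Let $V\in L^\infty(\mathbb T^d)$ be real, and let $\mathcal O\subset\mathbb R\times\mathbb T^d$ have positive measure. Then*
$$\|u_0\|_{L^2(\mathbb T^d)}\le C_{V,\mathcal O}\|e^{\mathrm it(\Delta-V)}u_0\|_{L^2(\mathcal O)}.$$

### Previous results

Bourgain conjectured the estimate of Corollary 2 on the square torus for $p<\frac{2(d+2)}d$, and that of Corollary 3 for $p<\frac{2n}{n-2}$ [B1, B2]. Bourgain and Demeter [BD] proved (1.1) for $p\le\frac{2(n+1)}{n-1}$ with a loss $C_\varepsilon\eta^{-\varepsilon}$.

For curves in the plane, the lossless $L^4$ bound is classical [Z]. The range $p<6$ was reached in 2026 by Deng, Fan, Guo, Guo and Luo [DFGGL] for Strichartz estimates (see also Li–Yung [LY]), by Xie and Zhang [XZ] for eigenfunctions, and by Du [Du] for decoupling.

In higher dimensions, Herr and Kwak [HK] proved the $L^4$ Strichartz estimate on the square two-torus with a loss $(\log N)^{1/4}$, which is necessary [TT]. Sharp power bounds are known for large $p$ [KV, P]. Quinn [Q] proved lossless estimates on time intervals that shrink with the frequency. To our knowledge, Theorem 1 and Corollaries 2 and 3 were not known for any $p>2$; see the accounts in [BZ, WX].

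Corollary 4 is Conjecture 1.1 of Burq and Zhu [BZ]. They proved it for $d=1$, for $d=2$ when $\mathcal O$ is a product of a time set and a space set, and for certain further classes of $V$ and $\mathcal O$. For open $\mathcal O$ it was known when $V$ is Riemann integrable [AM] or $d\le3$ (see [BZ]).

By [TT], the ranges in Theorem 1 for $n=3$ and in Corollary 2 for $d=2$ are sharp. We do not reach the full conjectured ranges in higher dimensions or in Corollary 3.

### Method

Our argument has some resemblance to the scheme of Quinn [Q]. There one splits by height, separates transversal from non-transversal interactions as in [BG], and uses a number of scales independent of the frequency, so that constant losses are harmless. In our problem all scales can matter. We show instead that, up to a small error, each frequency needs only boundedly many scales of its own (Lemma 4.1). A height splitting then raises the order of transversality by one, so the iteration has only $n$ steps.

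We also use heat-flow monotonicity in the spirit of [BCT, T], applied to vector fields with controlled divergence (compare [DP]), and the high-frequency orthogonality of [GMW]. Partitions adapted to mass rather than length appear in [CDW, JW].

## 2. Set-up

We prove Theorem 1(a) for functions with values in any separable Hilbert space, by induction on $n$. The same argument proves the base case $n=2$, $p<4$. The case $p=2$ is Plancherel's theorem, so let $r=p/2\in(1,2)$. Implicit constants depend only on $n,p$ unless indicated.

Suppose the theorem fails. An $\eta$-separated set is a union of $O(L^n)$ sets that are $L\eta$-separated. Hence there is a sequence of $L\eta$-separated sets $\Theta\subset S^{n-1}$ along which
$$L\to\infty,\qquad D\to\infty,$$
where $D<\infty$ is the best constant in (1.1) for $(\Theta,\eta)$. In particular $\eta\le2/L\to0$. The notation $o(1)$ refers to this sequence, with all auxiliary parameters fixed. We always work sufficiently far along the sequence.

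A *wave* is a Hilbert-valued sum $f=\sum_{\theta\in\Theta}f_\theta$, where $f_\theta\in L^p$ has spectrum in $\mathcal R_\theta=\mathcal R(\theta,\eta)$. Its *indices* are the $\theta$ with $f_\theta\ne0$. We write $f_S=\sum_{\theta\in S}f_\theta$ for subsums, and $m(f)=\sum\|f_\theta\|_p^2$. Thus
$$\big\||f|^2\big\|_r\le D^2m(f).$$

If $\omega$ is a probability measure, then $\omega*|f|^2=|f'|^2$ for a wave $f'$ with the same indices and $m(f')\le m(f)$. Indeed, take $f'(x)=f(x-\cdot)\in L^2(\omega)$.

### The multilinear constants

Fix a small $\delta=\delta(n,p)>0$. Nonzero waves $f_1,\dots,f_k$ with $m(f_i)\le1$ are *admissible* if there are $\rho\ge\eta/\delta$ and unit vectors $\xi_1,\dots,\xi_k$ such that
$$\Big|\sum c_i\xi_i\Big|\ge\rho|c|\quad\text{for all }c\in\mathbb R^k,$$
and the indices of $f_i$ lie within $\delta\rho$ of $\xi_i$. Note that $\rho\le 1$. Define
$$\beta_k=\sup\ D^{-p}\int\prod_{i=1}^k|f_i|^{p/k},$$
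the supremum being over admissible tuples, with $\sup\emptyset=0$.

**Proposition A.** *If $1\le k<n$ and $\beta_{k+1}=o(1)$, then $\beta_k=o(1)$.*

**Proposition B.** $\beta_n=o(1)$.

Together these give $\beta_1=o(1)$. But covering the sphere by $O(1)$ caps of radius $\delta$ gives $D\lesssim\beta_1^{1/p}D$. This contradiction proves Theorem 1(a). It remains to prove the two propositions.

### Two orthogonality lemmas

Consider a grid of congruent rectangular boxes $Q$ with all sides $\gtrsim\eta$. Let $w$ be the probability density $c(1+|x|)^{-n-1}$ rescaled to the dual box. For cubes of side $\ell$ it is $w_\ell(x)=c\ell^n(1+\ell|x|)^{-n-1}$.

**Lemma 2.1.** *Every wave satisfies $w*|f|^2\lesssim\sum_Qw*|f_Q|^2$.*

*Proof.* Rescale to unit cubes, and fix a nonzero Schwartz function $\phi$ with compact spectrum. Plancherel's theorem and bounded overlap give $|\phi|^2*|f|^2\lesssim\sum_Q|\phi|^2*|f_Q|^2$. Convolve with $w$ and use $w*|\phi|^2\approx w$. ∎

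Say that $v$ *crosses* a set $A$ if $a\mapsto v\cdot a$ takes both a positive and a negative value on $A$.

On $\mathcal R_\theta$ we have $|(\zeta-\theta)\cdot\theta|\le\eta^2$. So if $v\in\mathcal R_\theta-\mathcal R_{\theta'}$ and $t=|\theta-\theta'|\ge L\eta$, then $v\cdot\theta\ge t^2/2-\eta t-2\eta^2$. By symmetry,
$$v\cdot\theta>0>v\cdot\theta',\qquad |v-(\theta-\theta')|\le2\eta\le|v|/10.\tag{2.1}$$
Put $f^\circ=|f|^2-\sum_\theta|f_\theta|^2$. Then $\|f^\circ\|_r\le2D^2m(f)$, and every frequency of $f^\circ$ crosses the index set of $f$.

**Lemma 2.2.** *Let $\mu$ be a measure of mass at most $1$ on a finite set. Let $A_z\subset\mathbb R^n$ have at most $2^n$ points, and suppose that $\mu\{z:v\text{ crosses }A_z\}\le\varepsilon\le1$ for every $v$. Let $\varphi_z\in L^r\cap L^2$ satisfy $\|\varphi_z\|_r\le1$ and $\widehat{\varphi_z}(v)=0$ unless $v$ crosses $A_z$. Then*
$$\Big\|\sum_z\mu(z)\varphi_z\Big\|_r\lesssim_\kappa\varepsilon^\kappa\qquad\text{for every }0<\kappa<1-1/r.$$

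*Proof.* Let $\Gamma_z$ be the Fourier projection onto $\{v:v\text{ crosses }A_z\}$. This set is a Boolean combination of $O(1)$ half-spaces, so $\Gamma_z$ has norm $O_q(1)$ on $L^q$ for $1<q<\infty$. Hence $(\varphi_z)\mapsto\sum\mu(z)\Gamma_z\varphi_z$ has norm $O_q(1)$ from $L^q(\mu\times dx)$ to $L^q$. For $q=2$ its norm is at most $\varepsilon^{1/2}$, by Plancherel and Cauchy–Schwarz. Interpolate between $2$ and $q$ close to $1$. ∎

## 3. Heat flow

For a basis $b_1,\dots,b_n$ of $\mathbb R^n$ put
$$X_l=b_l\cdot\nabla,\qquad P_s=e^{s\sum X_l^2},\qquad \Box=\sum X_l^2-\partial_s,\qquad \Big|\sum c_lb_l\Big|_b=|c|.$$
A bounded smooth $F\ge0$ is *almost invariant along $v$ at scale $\ell$* if
$$v\cdot\nabla F=\operatorname{div}J+U,\qquad |J|_b\le C_n\delta F,\qquad |U|\le C_n\ell F.$$
The constants in this section do not depend on $\delta$.

**Lemma 3.1.** *Let $k\le n$, $\alpha>0$ and $\alpha(k-1)<1$, and let $\delta$ be small in terms of $n,\alpha$. Let $F_1,\dots,F_k\ge0$ be bounded, smooth and nonzero. Let $\Lambda\subset\{1,\dots,n\}$, and suppose that for each $l\in\Lambda$ some $F_{i(l)}$ is almost invariant along $b_l$ at scale $\ell$. Then for $0<s\lesssim\ell^{-2}$ there is a smooth $\Psi\approx\prod_i(P_sF_i)^\alpha$ such that, for every $j$,*
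$$\Box\Psi\le\Psi\Big(C\sum_{l\notin\Lambda}|X_l\log P_sF_j|^2-c\sum_{l=1}^n|X_l\log P_sF_j|^2\Big).\tag{3.1}$$
*If $\Lambda=\{1,\dots,n\}$, then for these $s$,*
$$P_s\Big(\prod_iF_i^\alpha\Big)\lesssim\prod_i(P_sF_i)^\alpha.\tag{3.2}$$

*Proof.* Put $z_{il}=X_l\log P_sF_i$. For $l\in\Lambda$, write the corresponding field as $J=\delta\sum_hJ_{lh}b_h$, and put $u_{lh}=P_sJ_{lh}/P_sF_{i(l)}$. Then $|u|\lesssim1$. Applying $P_s$ to the invariance identity gives
$$z_{i(l)l}=\delta\sum_h\big(X_hu_{lh}+u_{lh}z_{i(l)h}\big)+O(\ell).$$
Hence
$$z_{i(l)l}^2\lesssim\delta^2(|Xu|^2+|z|^2)+\ell^2.\tag{3.3}$$

We have $\Box\log P_sF_i=-\sum_lz_{il}^2$ and $\Box u_{lh}=-2\sum_{l'}z_{i(l)l'}X_{l'}u_{lh}$. The second identity gives $\Box|u|^2\ge|Xu|^2-C|z|^2$. For small $\tau>0$, put $\varphi=\alpha\sum_i\log P_sF_i-\tau|u|^2$. Then
$$e^{-\varphi}\Box e^\varphi=\Box\varphi+|X\varphi|^2\le\sum_lq(z_{1l},\dots,z_{kl})+C\tau|z|^2-\tfrac\tau2|Xu|^2,$$
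where $q(y)=\alpha^2(\sum y_i)^2-\alpha|y|^2$.

Since $\alpha(k-1)<1$, the form $q$ is negative definite on each coordinate hyperplane. So $q(y)\le Cy_i^2-c|y|^2$ for every $i$. Use $i=i(l)$ and (3.3) when $l\in\Lambda$, and $i=j$ otherwise. Choose $\tau$ small, and then $\delta$ small. This gives (3.1) for $\Psi=e^{\varphi+C\ell^2s}$.

If $\Lambda=\{1,\dots,n\}$, then $\Psi$ is a bounded supersolution. The maximum principle gives $P_{s-s'}\Psi(s')\le\Psi(s)$. Let $s'\to0$ to obtain (3.2). ∎

The next lemma is a version of Rubio de Francia's iteration.

**Lemma 3.2.** *Let the indices of a wave $f$ lie within $\delta\rho\ge\eta$ of a unit vector $\xi$. There is a wave $\tilde f$ with $|f|\le|\tilde f|$ and $\|\tilde f_\theta\|_p\le2^{n+2}\|f_\theta\|_p$ such that*
$$\rho^{-1}\xi\cdot\nabla|\tilde f|^2=\operatorname{div}J+U,\qquad|J|\le C_n\delta|\tilde f|^2,\qquad|U|\le C_n\eta|\tilde f|^2.$$
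*If also $\eta|v|\le\ell$ and $|v\cdot\theta|\le\ell$ for all indices $\theta$, we can arrange that $\big|v\cdot\nabla|\tilde f|^2\big|\le C_n\ell|\tilde f|^2$.*

*Proof.* Let $\mathcal D_1,\mathcal D_2,\dots$ be the commuting operators
$$\frac{\partial_l-\mathrm i\xi_l}{C\delta\rho}\quad(1\le l\le n),\qquad\frac{\Delta+1}{C\eta^2},\qquad\frac{v\cdot\nabla}{C\ell},$$
the last being included only when $v$ is given. Their symbols are polynomials of degree at most $2$ and of size $O(1/C)$ on a box containing $\mathcal R_\theta$. For large $C=C(n)$, Bernstein's inequality shows that each has $L^p$ norm at most $1/2$ on functions with spectrum in $\mathcal R_\theta$.

Let $\tilde f=(\mathcal D^af)_a$ be the $\ell^2$ direct sum over all multi-indices $a$. The norm bounds follow, and $|\mathcal D_l\tilde f|\le|\tilde f|$ pointwise for each $l$. This gives the last assertion. The first follows from the identity
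$$\xi\cdot\nabla|\tilde f|^2=-\operatorname{div}\operatorname{Im}\langle(\nabla-\mathrm i\xi)\tilde f,\tilde f\rangle+\operatorname{Im}\langle(\Delta+1)\tilde f,\tilde f\rangle$$
and $\eta^2/\rho\le\eta$. ∎

**Lemma 3.3.** *Let $1<a<r$ and $0\le u_0\le N_0\in L^r$. Put $u=P_su_0$ and $N=P_sN_0$. Then*
$$\int_0^\infty\!\!\int N^{r-a}u^{a-2}|Xu|^2\,dx\,ds\lesssim_a\|N_0\|_r^r.$$
*Consequently $\int_0^\infty\!\int N^{r-2}|Xu|^2\lesssim\|N_0\|_r^r$ for every real $u_0$ with $|u_0|\le N_0$.*

*Proof.* Convexity gives $\Box(u^a+N^a)^{r/a}\gtrsim N^{r-a}u^{a-2}|Xu|^2$. Integrate in $x$ and $s$. The spatial derivatives contribute nothing, as one sees by testing against cutoffs $\chi(x/R)$ with $R\to\infty$, because $(u^a+N^a)^{r/a}$ is bounded in $L^1(dx)$. For the consequence, apply this to the positive and negative parts of $u_0$. ∎

For an admissible tuple we use the *adapted basis*: $b_i=\xi_i/\rho$ for $i\le k$, completed by an orthonormal basis of $V^\perp$, where $V=\operatorname{span}(\xi_1,\dots,\xi_k)$. Then $|v|_b\le|v|$ and $|\nabla u|\le|Xu|$. Moreover, $P_s$ is $e^{s\Delta}$ followed by convolution with a probability measure.

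In this basis $|\tilde f_i|^2$ is almost invariant along $b_i$ at every scale $\ell\ge\eta$. Lemma 2.1, with cubes of side $\eta$, gives
$$\big\|P_{\eta^{-2}}|f|^2\big\|_r\lesssim m(f).\tag{3.4}$$

## 4. Boundedly many scales for each frequency

A *chain* of a wave $f$ is a finite sum
$$H=\sum_{j:\,2^{-j}\ge L\eta/4}\mathcal K_j\langle g_j,h_j\rangle,$$
where $g_j,h_j$ are subsums of $f$ with
$$\sum_jm(g_j)\le6,\qquad\big\|\sup_j|h_j|^2\big\|_r\le6D^2.$$
Here $\mathcal K_j$ is the multiplier with symbol $\psi(2^jv)$. The function $\psi$ belongs to a finite family, depending only on $n$, of smooth functions supported in $\{1/2\le|v|\le2\}$.

**Lemma 4.1.** *For each $\varepsilon>0$ there is $M=M(n,p,\varepsilon)$ with the following property. If $m(f)\le1$, then $|f|^2=G+\operatorname{Re}\sum H$, where the sum has at most $M$ chains and $\|G\|_r\le\varepsilon D^2+C$.*

*Proof.* **Step 1: sign patterns.** Fix a finite $\frac1{100}$-net $\mathcal Y_*$ of the sphere. For a finite $\mathcal Y\supset\mathcal Y_*$, let $\mathcal Y'$ be the set of unit vectors orthogonal to $n-1$ linearly independent elements of $\mathcal Y$. Thus $|\mathcal Y'|\le2|\mathcal Y|^{n-1}$.

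For $v\ne0$, consider the vectors $u$ such that
$$y\cdot u\ \text{ is zero or has the same sign as }y\cdot v,\quad\text{for all }y\in\mathcal Y.\tag{4.1}$$
They form a pointed polyhedral cone containing $v$, whose edges are spanned by elements of $\mathcal Y'$. By Carathéodory's theorem, $v$ is a positive combination of a set $\mathcal Y[v]\subset\mathcal Y'$ of at most $n$ vectors satisfying (4.1).

Each $u\in\mathcal Y[v]$ is within $1/10$ of $v/|v|$. Otherwise a point of $\mathcal Y_*$ near the direction of $u-v/|v|$ would violate (4.1).

Let $\mu(\theta)=\|f_\theta\|_p^2$, and let $\varepsilon_0>0$ be small. Intersections of two open half-spaces have finite VC dimension. By the $\varepsilon$-net theorem [HW], there is a set $\mathcal Y_0\supset\mathcal Y_*$ of $O_{\varepsilon_0}(1)$ points that meets every such intersection of $\mu$-measure greater than $\varepsilon_0$. Put
$$\mathcal Y_1=\mathcal Y_0'\cup\mathcal Y_*,\qquad\mathcal Y_2=\mathcal Y_1'\cup\mathcal Y_*,\qquad A_\theta=\mathcal Y_1[\theta]\subset\mathcal Y_2.$$
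We claim that
$$\mu\{\theta:v\text{ crosses }A_\theta\}\le n^2\varepsilon_0\quad\text{for every }v.\tag{4.2}$$

Suppose $v\cdot a>0$ for some $a\in A_\theta$. Then $u\cdot a>0$ for some $u\in\mathcal Y_0[v]$. As $u\in\mathcal Y_1$, (4.1) gives $u\cdot\theta>0$. The same holds for negative signs. So if $v$ crosses $A_\theta$, then $\theta$ lies in a wedge $\{y:u\cdot y>0>u'\cdot y\}$ with $u,u'\in\mathcal Y_0[v]$. By (4.1), these wedges miss $\mathcal Y_0$. This proves (4.2).

**Step 2: classes.** Take a smooth partition of unity $1=\sum_e\sum_{j\in\mathbb Z}\psi_e(2^jv)$ on $v\neq0$. Here $e$ runs over $O(1)$ unit vectors, and $\psi_e$ is supported where $1/2\le|v|\le2$ and $|v/|v|-e|\le1/10$. The multiplier $\Gamma_e$ with symbol $\sum_j\psi_e(2^jv)$ is bounded on $L^r$ by Mikhlin's theorem. It suffices to decompose each $\Gamma_e|f|^2$.

Partition the indices of $f$ into $O_{\varepsilon_0}(1)$ classes $\Omega$ according to the signs ($+$, $0$ or $-$) of $u\cdot\theta$, for all $u\in\mathcal Y_2'$ with $|u-e|\le1/5$. Then
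$$\Gamma_e|f|^2=\Gamma_e\sum_\theta|f_\theta|^2+\sum_\Omega\Gamma_ef_\Omega^\circ+\sum_{\Omega\ne\Omega'}\Gamma_e\langle f_\Omega,f_{\Omega'}\rangle.$$
The first term is $O(1)$ in $L^r$.

Let $v$ be a frequency of $\Gamma_ef_\Omega^\circ$, and let $\theta\in\Omega$. By (2.1), $v\cdot\theta'>0$ for some $\theta'\in\Omega$. So $u\cdot\theta'>0$ for some $u\in\mathcal Y_2[v]$. Since $|u-e|\le1/5$, also $u\cdot\theta>0$, and hence $u\cdot a>0$ for some $a\in A_\theta\subset\mathcal Y_2$. By (4.1), $v\cdot a>0$. Negative signs are treated in the same way, so $v$ crosses $A_\theta$.

Apply Lemma 2.2 and (4.2) to $\varphi_\theta=\Gamma_ef_\Omega^\circ/(CD^2\mu(\Omega))$, where $\theta\in\Omega$. The second term is then $O(\varepsilon_0^\kappa D^2)$ in $L^r$. Choose $\varepsilon_0$ small, and put the real parts of the first two terms into $G$.

**Step 3: distinct classes.** For $\Omega\ne\Omega'$, some $u$ as above has different signs on the two classes. So $|u\cdot\theta|+|u\cdot\theta'|=|u\cdot(\theta-\theta')|$ for $\theta\in\Omega$ and $\theta'\in\Omega'$.

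Suppose $v\in\mathcal R_\theta-\mathcal R_{\theta'}$ and $\psi_e(2^jv)\ne0$. Then $u\cdot v\ge0.95|v|$. By (2.1), $2^{-j}\ge L\eta/4$, and one of $|u\cdot\theta|$, $|u\cdot\theta'|$ lies in $[2^{-j-3},2^{-j+2}]$.

Let $f_{\Omega,j}$ be the subsum of $f_\Omega$ over the $\theta$ with $|u\cdot\theta|$ in this interval, and define $f_{\Omega',j}$ likewise. With $\psi=\psi_e$, we have shown that
$$\mathcal K_j\langle f_\Omega,f_{\Omega'}\rangle=\mathcal K_j\big(\langle f_{\Omega,j},f_{\Omega'}\rangle+\langle f_\Omega,f_{\Omega',j}\rangle-\langle f_{\Omega,j},f_{\Omega',j}\rangle\big).$$
Each index is selected for at most six values of $j$. Summing in $j$ therefore gives three chains, after conjugating the middle one, which does not change its real part. ∎

## 5. Proof of Proposition A

Let $f_1,\dots,f_k$ be admissible. At the cost of a constant, replace $f_i$ by $2^{-n-2}\tilde f_i$. Use the adapted basis, and write
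$$F_i=P_s|f_i|^2,\qquad F=\max_iF_i,\qquad B=\prod_iF_i^{r/k}.$$
Let $\Pi_{V'}$ denote the orthogonal projection onto $(V')^\perp$.

Choose one index $\theta_i$ of each $f_i$, and let $V'$ be their span. Since $|\sum c_i(\theta_i-\xi_i)|\le\sqrt n\,\delta\rho|c|$, we have
$$\Big|\sum c_i\theta_i\Big|\ge\tfrac\rho2|c|,\qquad|\Pi_Vy|\le|\Pi_{V'}y|+C_n\delta|y|.\tag{5.1}$$

Apply Lemma 3.1 with $\Lambda=\{1,\dots,k\}$, $\ell=\eta$ and $\alpha=r/k$. This is allowed because $k\le n-1$. At each point take $j$ with $F_j=F$. The negative term in (3.1) absorbs the error in (5.1), so
$$\Box\Psi\lesssim\mathcal P:=BF^{-2}\min_{V'}\sum_i|\Pi_{V'}\nabla F_i|^2.$$
Integrating over $0<s\le\eta^{-2}$ as in Lemma 3.3, and using (3.4), we get
$$\int\prod_i|f_i|^{p/k}\lesssim1+\int_0^\infty\!\!\int\mathcal P\,dx\,ds.\tag{5.2}$$

### Height splitting

Fix $0<\varepsilon<1$, and write $|f_i|^2=G_i+\operatorname{Re}\sum H$ by Lemma 4.1. Let $W$ be the sum of $\sup_j|h_j|^2$ over all the chains involved, and let $W^*$ be its Hardy–Littlewood maximal function. Put
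$$N_0=\sum_i|f_i|^2+\varepsilon^{-1}\sum_i|G_i|+M^{-1}W^*,\qquad N=P_sN_0,$$
$$E_s=\{x:\min_iF_i\ge\varepsilon N\}.$$
Then $\|N_0\|_r\lesssim D^2$, with a constant independent of $\varepsilon$.

Fix $a\in(1,r)$ with $r-a\le r/k$. Outside $E_s$ we have $B\le F^a(\varepsilon N)^{r-a}$, so
$$\mathcal P\le\varepsilon^{r-a}N^{r-a}\sum_iF_i^{a-2}|\nabla F_i|^2.$$
By Lemma 3.3, this region contributes $O(\varepsilon^{r-a}D^p)$ to (5.2).

On $E_s$ we have $BF^{-2}\le\varepsilon^{r-2}N^{r-2}$. By Lemma 3.3 applied to $G_i/\varepsilon$, the terms $G_i$ contribute $O(\varepsilon^rD^p)$. It remains to treat the chains.

### A random choice of $V'$

Fix $0<\gamma<1$. For each $s$ put
$$\lambda=\gamma s^{-1/2},\qquad\ell=\frac{\delta\lambda}{6\sqrt n},\qquad\mathcal A\varphi=P_s(w_\ell*\varphi).$$
Use a grid of cubes $Q$ of side $\ell$. For each tuple $\mathbf Q=(Q_1,\dots,Q_k)$ with all $f_{i,Q_i}\ne0$, choose an index $\theta_i$ of each $f_{i,Q_i}$. Let $V_{\mathbf Q}$ be their span, and write $\Pi=\Pi_{V_{\mathbf Q}}$.

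We bound the minimum in $\mathcal P$ by the average with respect to the probabilities
$$\pi(\mathbf Q,x)=\prod_{i=1}^k\frac{\mathcal A|f_{i,Q_i}|^2(x)}{\sum_Q\mathcal A|f_{i,Q}|^2(x)}.$$
The kernel of $e^{s\Delta}$ is $\lesssim_\gamma w_\ell\lesssim e^{s\Delta}w_\ell$. So Lemma 2.1 gives
$$\sum_Q\mathcal A|f_{i,Q}|^2\gtrsim_\gamma F_i\ge\varepsilon N\quad\text{on }E_s.\tag{5.3}$$
Also, the definition of $w_\ell$ gives
$$\pi(\mathbf Q,x)\le(1+\ell|y|)^{2k(n+1)}\pi(\mathbf Q,x-y).\tag{5.4}$$
Let $\nu$ be the measure $D^{-p}1_{E_s}N^r\pi(\mathbf Q,x)\,dx$ on pairs $(\mathbf Q,x)$. Its total mass is $O(1)$.

Fix a chain. For each of its nonzero terms put $t=2^{-j}\sqrt s$ and
$$Y_j=\frac{\sqrt s\,|\Pi\nabla P_s\mathcal K_j\langle g_j,h_j\rangle|}{m(g_j)^{1/2}N}.$$
We will prove that, uniformly in $j$, $s$ and the waves,
$$\|Y_j\|_{L^{2r}(\nu)}\lesssim M^{1/2}\min(t,t^{-1}),\tag{5.5}$$
$$\int Y_j\,d\nu\lesssim\gamma+o(1)\qquad\text{if }\gamma\le t\le\gamma^{-1}.\tag{5.6}$$

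Assume these for now. Interpolation gives $\|Y_j\|_{L^2(\nu)}\lesssim M^{1/2}\gamma^c\min(t,t^{-1})^c$ for all $t$, with some $c=c(p)>0$. By Cauchy–Schwarz in $j$,
$$\int_0^\infty\Big\|\sum_jm(g_j)^{1/2}Y_j\Big\|_{L^2(\nu)}^2\frac{ds}s\lesssim M\gamma^{2c}\sum_jm(g_j)\lesssim M\gamma^{2c}.$$
There are $O(M)$ chains, so (5.2) yields
$$\limsup\beta_k\lesssim\varepsilon^{r-a}+\varepsilon^r+\varepsilon^{r-2}M^3\gamma^{2c}.$$
Letting $\gamma\to0$ and then $\varepsilon\to0$ proves Proposition A.

In the proofs of (5.5) and (5.6), write $g=g_j/m(g_j)^{1/2}$ and $h=h_j$.

### Proof of (5.5)

The kernel of $\sqrt s\,\nabla e^{s\Delta}\mathcal K_j$ is bounded by $C\min(t,t^{-1})\,e^{s\Delta}w_{2^{-j}}$. For $t\le1$, put the derivative on $\mathcal K_j$. For $t\ge1$, the kernel is $O(t^{-n-2}w_{2^{-j}})$, while $e^{s\Delta}w_{2^{-j}}\gtrsim t^{-n-1}w_{2^{-j}}$.

Since $w_{2^{-j}}*|h|^2\lesssim W^*\le MN_0$, Cauchy–Schwarz gives
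$$Y_j^2\lesssim M\min(t,t^{-1})^2\,P_s(w_{2^{-j}}*|g|^2)/N.$$
As $\||g|^2\|_r\le D^2$, (5.5) follows.

### Proof of (5.6)

Here $\ell\gtrsim\gamma^2L\eta$, so $\ell\ge\eta$. Take an even $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-5,5]$. Split the symbol $\mathrm i\gamma\,\Pi v/\lambda$ of $\sqrt s\,\Pi\nabla$ using $\chi(|\Pi v|/\lambda)$ and $1-\chi(|\Pi v|/\lambda)$. This gives $Y_j\le Y'+Y''$.

**The first piece.** It is convolution with a Schwartz density on $V_{\mathbf Q}^\perp$, at scale $\lambda^{-1}\le\ell^{-1}$ and of total variation $O(\gamma)$. Thus
$$NY'\lesssim\gamma\,\omega_{\mathbf Q}*\Phi,\qquad\Phi=|P_s\mathcal K_j\langle g,h\rangle|,$$
for probability measures $\omega_{\mathbf Q}$ with $\int(1+\ell|y|)^{2k(n+1)}d\omega_{\mathbf Q}\lesssim1$. By Jensen's inequality and (5.4),
$$\int(Y')^rd\nu\lesssim\gamma^rD^{-p}\sum_{\mathbf Q}\int\pi(\mathbf Q,x)\Phi(x)^rdx\lesssim\gamma^r.$$

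**The second piece.** Call a cube $Q$ *far* if $\operatorname{dist}(Q,V_{\mathbf Q})\ge\lambda$. Put
$$\mathcal Sg=\sum_Q\mathcal A|g_Q|^2,\qquad\mathcal S^{\rm far}g=\sum_{Q\text{ far}}\mathcal A|g_Q|^2.$$
The parts of $g$ and $h$ in cubes that are not far have spectrum within $2\lambda$ of $V_{\mathbf Q}$. The second piece therefore annihilates their inner product. Composed with $\mathcal K_j$, it has a kernel of size $O_\gamma(w_\ell)$, since $\lambda$, $\ell$ and $2^{-j}$ are comparable up to powers of $\gamma$. By Cauchy–Schwarz and Lemma 2.1,
$$NY''\lesssim_\gamma(\mathcal S^{\rm far}g\cdot\mathcal Sh)^{1/2}+(\mathcal Sg\cdot\mathcal S^{\rm far}h)^{1/2}.$$

Hölder's inequality gives $\int(\mathcal Sg+\mathcal Sh)/N\,d\nu\lesssim1$. So it suffices to prove $\int\mathcal S^{\rm far}g/N\,d\nu=o(1)$, the proof for $h$ being identical.

Fix $Q$ with $g_Q\ne0$, and put
$$Z_0=\frac{\mathcal A|g_Q|^2}{m(g_Q)},\qquad Z_i=\frac{\mathcal A|f_{i,Q_i}|^2}{m(f_{i,Q_i})}\quad(1\le i\le k).$$
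All of these have $L^r$ norm at most $D^2$. Since $\sum_Qm(g_Q)\le1$, it is enough to show that, uniformly in $Q$,
$$\int1_{\{Q\text{ far}\}}\frac{Z_0}N\,d\nu=o(1).\tag{5.7}$$

**A far cube gives a new transversal direction.** Suppose $Q$ is far, and let $\theta_0$ be an index of $g_Q$. It is an index of some $f_{i_0}$, so $z=\theta_0-\theta_{i_0}$ satisfies
$$\lambda\le\operatorname{dist}(z,V_{\mathbf Q})\le|z|\le2\delta\rho\le\rho.$$
Write $y=\sum_{i=0}^kc_i\theta_i=c_0z+\sum_{i=1}^kc_i'\theta_i$. Then $|c_0|\le|y|/\lambda$, and (5.1) gives $|c'|\le4|y|/\lambda$. Hence $|y|\ge\lambda|c|/6$.

The cubes have diameter $\delta\lambda/6\ge\eta$. By the averaging remark in Section 2, $Z_0,\dots,Z_k$ are therefore the squared moduli of an admissible tuple with parameter $\lambda/6$. Thus
$$\int\prod_{i=0}^kZ_i^{r/(k+1)}\le\beta_{k+1}D^p.\tag{5.8}$$

Let $R>1$, and split the integral in (5.7) into three regions. Constants may now depend on $\varepsilon$ and $\gamma$.

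1. The region $Z_0>RN$ contributes at most $R^{1-r}D^{-p}\int Z_0^r\le R^{1-r}$.

2. For $i\ge1$, (5.3) gives
$$\nu\{Z_i>RN\}\lesssim D^{-p}\sum_{Q_i}m(f_{i,Q_i})\int_{Z_i>RN}N^{r-1}Z_i\le R^{1-r}.$$
Since $\|Z_0/N\|_{L^r(\nu)}\le1$, these sets contribute $O(R^{-(r-1)^2/r})$.

3. In the remaining region, $Z_i\le RN$ for all $0\le i\le k$. Then $\prod_{i=0}^k(Z_i/N)\le R^{k+1}\prod_{i=0}^k(Z_i/N)^{r/(k+1)}$. Also $\pi\lesssim\prod_{i=1}^km(f_{i,Q_i})Z_i/N$ by (5.3). By (5.8), this region contributes $O(R^{k+1}\beta_{k+1})=o(1)$.

As $R$ is arbitrary, (5.7) holds. This proves (5.6). ∎

## 6. Proof of Proposition B

Let $f_1,\dots,f_n$ be admissible, and use the adapted basis. If $r<\frac n{n-1}$, apply (3.2) to the functions $|\tilde f_i|^2$ with $s=\eta^{-2}$ and $\alpha=r/n$. Integrating and using (3.4) gives $\beta_n\lesssim D^{-p}$. This covers $n=2$.

Now let $n\ge3$ and $\frac n{n-1}\le r<\frac{n-1}{n-2}$. Choose
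$$1<r_0<\tfrac n{n-1},\qquad r<r_1<\tfrac{n-1}{n-2},\qquad0<\kappa<1-\tfrac1r$$
so that, writing $r=(1-\vartheta)r_0+\vartheta r_1$,
$$\frac{\vartheta r_1}{n-1}<\kappa r.\tag{6.1}$$
This is possible because, at the upper limits of $r_0,r_1,\kappa$, it reads $\frac\vartheta{n-2}<r-1=\frac{1-\vartheta}{n-1}+\frac\vartheta{n-2}$, with $\vartheta<1$.

The index sets of the $f_i$ are disjoint. On their union put $\mu(\theta)=\|f_{i,\theta}\|_p^2$, and define
$$I(S_1,\dots,S_n)=D^{-p}\int\prod_i|f_{i,S_i}|^{p/n}\le\prod_i\mu(S_i)^{r/n}.\tag{6.2}$$
With $\sigma=\min(1,n/p)$, the quantity $I^\sigma$ is subadditive under disjoint unions in each argument. Note that $r\sigma>1$.

### Slabs

A *slab at scale $\ell$* is a set
$$T=\{\theta:|v\cdot\theta|\le\max(\ell|v|_b,\ \eta|v|)\},\qquad v\ne0.$$
It is *thin* if $\eta|v|\ge\ell|v|_b$. All slabs at scale $\eta$ are thin. A set $S$ is *$K$-diffuse at scale $\ell$* if $\mu(S\cap T)\le1/K$ for every slab $T$ at that scale.

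**Lemma 6.1.** *If the indices of a wave $g$ lie in a thin slab, then $\|g\|_p\lesssim m(g)^{1/2}$. Hence $I=o(1)$ whenever one argument lies in a thin slab.*

*Proof.* Rotate so that $v$ is vertical, and write $\theta=(\theta',\theta_n)$, with $|\theta_n|\le\eta$. The horizontal projection of $\mathcal R_\theta$ lies in $\mathcal R(\theta'/|\theta'|,3\eta)\subset\mathbb R^{n-1}$. The points $\theta'/|\theta'|$ are $3\eta$-separated. Apply the theorem in dimension $n-1$, whose range contains $p$, on each horizontal slice. Then use Minkowski's inequality. ∎

**Lemma 6.2.** *Let a set $S$ of indices of $f_i$ be $K$-diffuse at scale $\ell/2$. If a wave $g$ has indices in $S$ and $\|g_\theta\|_p^2\lesssim\mu(\theta)$, then*
$$\big\|P_{\ell^{-2}}|g|^2\big\|_r\lesssim1+K^{-\kappa}D^2.$$

*Proof.* In suitable orthonormal coordinates, $|v|_b^2=\sum a_l^2v_l^2$ with $a_l>0$. Use a grid of boxes with sides $\max(\ell a_l,\eta)/(3\sqrt n)$. The kernel of $P_{\ell^{-2}}$ is a Gaussian with variances $2(\ell a_l)^{-2}$, so it has a Gaussian adapted to the dual box as a convolution factor. By Lemma 2.1,
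$$\big\|P_{\ell^{-2}}|g|^2\big\|_r\lesssim\Big\|\sum_Q|g_Q|^2\Big\|_r\lesssim1+\Big\|\sum_Qg_Q^\circ\Big\|_r.$$
Every frequency of $g_Q^\circ$ crosses the vertex set of $Q$. If $v$ crosses this vertex set, then $|v\cdot\theta|\le(\ell|v|_b+\eta|v|)/3$ throughout $Q$. So all boxes crossed by a given $v$ lie in one slab at scale $\ell/2$. Apply Lemma 2.2 with weights $\mu(S\cap Q)$. ∎

**Lemma 6.3.** *Let $2\eta\le\ell\le1/10$, and let $K$ be a fixed power of $2$. Suppose that some $S_{i'}$ is covered by $nK$ slabs at scale $\ell$, and that some $S_{i''}$ is $K$-diffuse at scale $\ell/2$. We allow $i'=i''$. Then, for some $c=c(n,p)>0$,*
$$I(S_1,\dots,S_n)\lesssim K^{-c}+o(1).$$

*Proof.* We may assume that $S_i$ consists of indices of $f_i$.

**Step 1: decomposition.** From each $S_i$ remove, $K^2-1$ times in succession, a slab at scale $\ell$ carrying the largest remaining mass. These masses are nonincreasing, so before step $t$ every slab carries remaining mass at most $1/t$.

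For $t=1,2,4,\dots,K^2/2$, give the label $t$ to the piece removed in steps $t,\dots,2t-1$. Give the label $K^2$ to the remainder. A piece with label $t$ is $t$-diffuse at scale $\ell$. If $t<K^2$, it is also covered by $t$ slabs.

The remainder of $S_{i'}$ has mass at most $n/K$, so by (6.2) we may discard it. By Lemma 6.1 we may also discard everything removed by a thin slab.

There are $O((\log 2K)^n)$ tuples of pieces, so it suffices to bound one. Let its labels be $t_i$, and let $g_i$ be the corresponding subsums, which we may assume nonzero. Renumber so that $t:=t_1$ is the least label. Then $t<K^2$, so $g_1=\sum_Tg_{1,T}$ is a sum over at most $t$ disjoint index sets, each inside a slab $T$ that is not thin.

Normalize the vectors $v_T$ defining these slabs by $|v_T|_b=1$. Then $\eta|v_T|\le\ell$, and $|v_T\cdot\theta|\le\ell$ on $T$. Splitting $g_1$ into $O(1)$ parts, we may assume that $|v_T-v|_b\le\delta$ for all $T$, where $v$ is one of the $v_T$ with $g_{1,T}\neq0$.

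**Step 2: two local estimates.** Put $\Phi=\min_i|g_i|^2$, $F_i=|\tilde g_i|^2$ and $s=\ell^{-2}$. By (3.2),
$$P_s(\Phi^{r_0})\lesssim\prod_{i=1}^n(P_sF_i)^{r_0/n}.\tag{6.3}$$

Next apply Lemma 3.2 to each $g_{1,T}$ with the extra vector $v_T$, and put $F_1^*=\sum_T|\tilde g_{1,T}|^2$. This is the squared modulus of a wave, namely the direct sum, and $\Phi\le tF_1^*$. It is almost invariant along $b_1$. It is also almost invariant along $v$ at scale $\ell$, because
$$v\cdot\nabla F_1^*=\operatorname{div}\sum_T(v-v_T)|\tilde g_{1,T}|^2+\sum_Tv_T\cdot\nabla|\tilde g_{1,T}|^2.$$

Write $v=\sum c_lb_l$, with $|c|=1$. For some index $\theta$ of $f_1$ we have $|\sum c_l\,\xi_l\cdot\theta|\le\rho\ell\le1/10$, while $\xi_1\cdot\theta\ge1/2$. Hence $|c_q|\ge1/(10n)$ for some $q\ne1$.

Replace $b_q$ by $v$. The new basis defines a comparable norm. Let $P'$ be its heat flow. For a suitable $C=C(n)$, the covariance of $P'_{Cs}$ dominates that of $P_s$ and is comparable to it. Therefore $P_s\varphi\lesssim P'_{Cs}\varphi$ for $\varphi\ge0$, and $\|P'_{Cs}\varphi\|_r\le\|P_s\varphi\|_r$.

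Put $F_i^*=F_i$ for $i\ne1,q$. Along each vector of the new basis, one of the $n-1$ functions $F_i^*$ with $i\ne q$ is almost invariant. Since $\frac{r_1}{n-1}(n-2)<1$, (3.2) gives
$$P_s(\Phi^{r_1})\lesssim t^{r_1/(n-1)}\prod_{i\ne q}(P'_{Cs}F_i^*)^{r_1/(n-1)}.\tag{6.4}$$

**Step 3: interpolation.** Put $t'_{i''}=\max(t_{i''},K)$, and $t_i'=t_i$ otherwise. These numbers are at most $K^2$ and $D\to\infty$. So Lemma 6.2 bounds $\|P_sF_i\|_r$ and $\|P_sF_i^*\|_r$ by $C(t_i')^{-\kappa}D^2$. By (6.3), (6.4) and Hölder's inequality,
$$\int\Phi^r=\int P_s(\Phi^r)\le\int\big(P_s(\Phi^{r_0})\big)^{1-\vartheta}\big(P_s(\Phi^{r_1})\big)^\vartheta\lesssim t^{\vartheta r_1/(n-1)}\prod_i(t_i')^{-\kappa e_i}D^p,$$
where $\sum e_i=r$ and $e_i\ge(1-\vartheta)r_0/n$.

We have $t_i'\ge t$ for all $i$, and $t'_{i''}\ge K$. So for small $c>0$ the product is at most $K^{-c}t^{-(\kappa r-c)}$. By (6.1), $\int\Phi^r\lesssim K^{-c}D^p$. Finally,
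$$\int\prod_i|g_i|^{p/n}\le\Big(\int\Phi^r\Big)^{1/n}\Big(\int\max_i|g_i|^p\Big)^{1-1/n}\lesssim K^{-c/n}D^p.\qquad∎$$

### Conclusion

Fix $0<\varepsilon<1$ and a large power of two $K$. Run through the scales $\ell=\eta,2\eta,4\eta,\dots$ not exceeding $1/10$. At each scale, as long as some slab carries remaining mass greater than $1/K$, remove its indices. Let $\Theta_\ell$ be the set removed at scale $\ell$. At most $nK$ slabs are removed in total, and what remains after scale $\ell$ is $K$-diffuse at that scale.

By Lemma 6.1, $\Theta_\eta$ contributes $o(1)$.

If $v\perp\xi_i$, then $|v\cdot\theta|\le\delta\rho|v|\le\delta\sqrt n\,|v|_b$ for all indices $\theta$ of $f_i$. So these indices lie in a single slab at the last scale. The set that is never removed therefore has mass at most $n/K$, and by (6.2) it contributes $O(K^{-c})$.

Group the sets $\Theta_\ell$ with $\ell\ge2\eta$ consecutively into $O(1/\varepsilon)$ groups $W_1,W_2,\dots$, so that each group is a single $\Theta_\ell$ or has mass at most $\varepsilon$. Consider $I(W_{j_1},\dots,W_{j_n})$.

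- If $j_{i'}<j_{i''}$ for some $i',i''$, then Lemma 6.3 applies at the last scale of $W_{j_{i'}}$.
- If all the groups equal a single $\Theta_\ell$, then Lemma 6.3 applies at that scale, because $\Theta_\ell$ survived scale $\ell/2$.
- Otherwise all the groups equal one $W_j$ of mass at most $\varepsilon$. By (6.2), these tuples contribute at most $\sum\mu(W_j)^{r\sigma}\le n\varepsilon^{r\sigma-1}$ to $I^\sigma$.

Hence, for some $c>0$,
$$\limsup\beta_n^\sigma\lesssim\varepsilon^{r\sigma-1}+\varepsilon^{-n}K^{-c}.$$
Let $K\to\infty$ and then $\varepsilon\to0$. This proves Proposition B, and with it Theorem 1(a). ∎

## 7. The remaining statements

**Theorem 1(b).** Fix the finite set $\Theta$. For small $\varepsilon$, the affine map $(\xi,\tau)\mapsto(\varepsilon\xi,\,1-\varepsilon^2\tau/2)$ sends the block over $\theta$ into
$$\mathcal R\Big(\big(\varepsilon\theta,\sqrt{1-\varepsilon^2|\theta|^2}\big),\,2\varepsilon\Big).$$
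The new centres are $\varepsilon$-separated, so they split into $O(1)$ sets that are $2\varepsilon$-separated. Since (1.1) is invariant under affine changes of frequency, part (a) applies. ∎

Below, $\phi$ is a fixed nonzero Schwartz function with compact spectrum.

**Corollary 2.** By density, let $u_0=\sum c_ke^{\mathrm ik\cdot x}$ be a finite sum over the dual lattice. This lattice is a finite union of $1$-separated sets. Take a Schwartz function $\psi$ with spectrum in $[-\frac12,\frac12]$ and $|\psi|\ge1$ on $[-1,1]$. For large $R$, Theorem 1(b) with $n=d+1$ applies to the functions
$$c_ke^{\mathrm i(k\cdot x+|k|^2t)}\phi(x/R)\psi(t).$$
Divide by $R^{d/p}$ and let $R\to\infty$. Periodicity in $x$ gives the estimate, after reversing time. ∎

**Corollary 3.** Let $u=\sum_{|k|=\lambda}c_ke^{\mathrm ik\cdot x}$ with $\lambda>0$. Choose $\eta$ so that the points $k/\lambda$ are $\eta$-separated. Apply Theorem 1(a) to $c_ke^{\mathrm ik\cdot x/\lambda}\phi(x/R)$, divide by $R^{n/p}$, and let $R\to\infty$. ∎

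**Corollary 4.** Let $Y_0$ be the closure of $C(\mathbb T^{1+d})$ in the multiplier norm
$$\|\chi\|_Y=\sup_{\|u_0\|_2=1}\|\chi\,e^{\mathrm it\Delta}u_0\|_{L^2(\mathbb T^{1+d})}.$$
We use the following case of the criterion of Burq and Zhu [BZ, Theorem 1.8]. If $V\in L^\infty(\mathbb T^d)\cap Y_0$ is real, and $\chi\in Y_0\setminus\{0\}$ is supported in $(-\pi,\pi)\times\mathbb T^d$, then
$$\|u_0\|_2\le C_{V,\chi}\|\chi\,e^{\mathrm it(\Delta-V)}u_0\|_{L^2((-\pi,\pi)\times\mathbb T^d)}.$$

Corollary 2 and Hölder's inequality give $\|\chi\|_Y\lesssim\|\chi\|_{L^q}$ for some $q<\infty$. Continuous functions are dense in $L^q$, so $L^\infty\subset Y_0$. After translating in time and shrinking $\mathcal O$, take $\chi=1_{\mathcal O}$. ∎
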